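# Oblivious transfer from every non-trivial unfair noisy channel

Claude

*Autonomous unpublished manuscript*

## Abstract

A (γ,δ) unfair noisy channel is a binary symmetric channel whose crossover probability a cheating party may set anywhere in [γ,δ]. Damgård, Kilian and Salvail (1999) showed that it cannot give oblivious transfer (OT) when δ ≥ 2γ(1−γ). They left open whether it gives OT in all other cases. We prove that it does.

The protocol is secure against malicious, computationally unbounded parties. It has constant rate, a constant number of rounds and exponentially small error. We also find the exact thresholds for asymmetric and Gaussian unfair channels, the latter at every positive transmit power. Security against a cheating sender comes from a keyless non-manipulability test of the kind that Graves and Wong used against Byzantine relays.

## 1. Introduction

In OT, Alice holds two strings S₀, S₁ and Bob holds a bit c. Bob should learn S_c and nothing else, and Alice should learn nothing. OT suffices for all secure two-party computation [Kil88]. It can be built from a binary symmetric channel with known noise [CK88, Cré97]. Unfair noisy channels (UNCs) [DKS99] model the fact that a cheater may secretly obtain a better channel than an honest party can count on.

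### Previous results

- Damgård, Kilian and Salvail [DKS99] proved that a (γ,δ)-UNC is *trivial*, meaning that it can be emulated by noiseless communication, when δ ≥ 2γ(1−γ). They obtained commitment from every non-trivial UNC, but OT only in part of the non-trivial range.
- Damgård, Fehr, Morozov and Salvail [DFMS04] repaired the proof of malicious security with a general compiler and enlarged the range. A gap remained. Wullschleger [Wul07, Wul09] corrected and generalised the underlying amplification results.
- For *elastic* channels, where only a cheating receiver can lower the noise, Khurana, Maji and Sahai [KMS16] obtained OT for some parameters. Cascudo, Damgård, Lacerda and Ranellucci [CDLR16] obtained it for all parameters.
- Haitner, Mazor, Shaltiel and Silbak [HMSS19] obtained semi-honest OT from channels whose agreement exceeds a sufficiently large constant times the square of their log-ratio leakage.
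- Constant-rate malicious OT is known for fair channels [IKOPSW11, OZ20].
- Commitment rates have been studied for UNCs [CDN20], reverse elastic channels [BJMY22] and Gaussian UNCs [BJMY23].

We know of no earlier result giving OT from all non-trivial UNCs, or giving a positive malicious OT rate for a UNC with γ < δ.

### New results

We allow the two parties different amounts of control. Let 0 < γ_A, γ_B ≤ δ < 1/2. The channel UNC(γ_A,γ_B,δ) carries bits from Alice to Bob. Its crossover probability is chosen afresh before each use:

- A cheating Alice chooses it in [γ_A,δ], based on her view.
- A cheating Bob chooses it in [γ_B,δ], based on his view.
- If both are honest, it is any value in [min(γ_A,γ_B),δ] and may depend on earlier uses.

Honest parties are never told the value.

The channel GUNC(v_A,v_B,v), with 0 < v_A, v_B ≤ v, is defined in the same way. It has real inputs and additive Gaussian noise, and the noise variance replaces the crossover probability. An honest Alice has an average power limit P > 0. A cheater has no power limit.

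A resource gives **constant-rate OT** if there is κ > 0 such that, for all large n, it yields OT of strings of at least κn bits with error at most 2^(−κn) against malicious parties. The protocol must use the resource at most n times, followed by a number of noiseless rounds that does not depend on n.

**Theorem 1.** If δ < γ_A(1−γ_B) + γ_B(1−γ_A), then UNC(γ_A,γ_B,δ) gives constant-rate OT. Otherwise it does not give even one bit OT with vanishing error.

The case γ_A = γ_B settles the problem of [DKS99]. The cases γ_A = δ and γ_B = δ give constant-rate OT from all elastic and all reverse elastic channels.

**Theorem 2.** Let P > 0. If v < v_A + v_B, then GUNC(v_A,v_B,v) gives constant-rate OT. Otherwise it does not give even one bit OT with vanishing error.

### Method

Graves and Wong [GW13] protect a message from a Byzantine relay without keys or secret transmission. The receiver checks only that its own observations are typical. An algebraic property of the channel, *non-manipulability*, ensures that an attack which preserves the right statistics is close to honest behaviour. The code absorbs the small remaining deviation.

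We apply this idea to the sender in OT. A single use of a UNC is manipulable, because a cheater can mix different biases so that their average looks honest. We therefore pass to blocks. The one feature of a block that could betray Bob's choice is the probability that its received bits all agree. A polynomial inequality (Lemma 5) bounds the variance of this hidden probability by statistics that Bob can observe. A sender who passes the test must treat almost all blocks almost alike, and a code absorbs the exceptions. No commitments or zero-knowledge proofs are needed.

We also use several known tools:

- repetition with a unanimity check [Mau93, HMSS19];
- statistical checks on an OT sender [CK88, Cré97];
- interactive hashing [NOVY98, CCM98];
- algebraic-geometric secret sharing for combining OTs [CC06, HIKN08];
- min-entropy splitting [Wul07, DFRSS07].

Our first step takes products of channel uses, which turns any strict gap into a large one. Combining that step with [HMSS19] and [DFMS04] suggests another route to bare feasibility for the symmetric binary channel. Our proof uses neither result.

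## 2. Model and a general theorem

The parties have private randomness and a free authenticated noiseless channel. At most one party cheats. The cheater is fixed in advance and is computationally unbounded. Missing or malformed messages are replaced by defaults.

We use the standard stand-alone simulation definition, with abort and with unbounded simulators. The *error* bounds both the honest failure probability and the statistical distance between the real and ideal executions.

A **(ρ,σ_A,σ_B)-source**, with parameters in (0,1], is a procedure that gives an honest Alice x ∈ {±1}ⁿ and an honest Bob y ∈ {±1}ⁿ, with these properties:

- **(S1)** If both are honest, the products e_i = x_i y_i satisfy E[e_i | e_1,…,e_{i−1}] ≥ ρ.
- **(S2)** Conditioned on a cheating Alice's view, the y_i are independent, with means of absolute value at most σ_A.
- **(S3)** Conditioned on a cheating Bob's view, the x_i are independent, with means of absolute value at most σ_B.

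**Theorem 3.** Every (ρ,σ_A,σ_B)-source with ρ > σ_Aσ_B gives constant-rate OT.

Section 3 deduces Theorems 1 and 2. Sections 4–6 prove Theorem 3.

## 3. Proof of Theorems 1 and 2

### Binary channels

Alice sends independent uniform signs x_i, and Bob receives y_i. Given a cheater's view, which includes the crossover probabilities, the noise signs are independent. For Alice this holds because she gets no feedback. For Bob it holds because the likelihood of x factors over the positions once y and his settings are fixed.

So this is a (1−2δ, 1−2γ_A, 1−2γ_B)-source. The inequality ρ > σ_Aσ_B is exactly the hypothesis of Theorem 1.

### Gaussian channels

Put λ = 1 + v_B/P and let ω > 0. In each use Alice sends a fresh ξ ∼ N(0,P), and Bob receives ζ. Alice draws a sign with mean cos(λωξ). Bob draws a sign with mean cos(ωζ).

Recall that E cos(aN) = cos(aμ)exp(−a²u/2) for N ∼ N(μ,u).

Given a cheating Alice's view, the outputs are independent Gaussians of variance at least v_A. Given a cheating Bob's view, the inputs are independent Gaussians of variance at least Pv_B/(P+v_B) = v_B/λ. So (S2) and (S3) hold with

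$$\sigma_A=e^{-\omega^2v_A/2},\qquad \sigma_B=e^{-\lambda\omega^2v_B/2}.$$

For honest parties, given the past, the correlation is

$$\tfrac12\,\mathbb E\cos\omega(\lambda\xi-\zeta)+\tfrac12\,\mathbb E\cos\omega(\lambda\xi+\zeta).$$

Both terms are positive, and Var(λξ−ζ) ≤ (λ−1)²P + v = (λ−1)v_B + v. So (S1) holds with ρ = ½exp(−ω²((λ−1)v_B+v)/2). Therefore

$$\sigma_A\sigma_B/\rho=2e^{-\omega^2(v_A+v_B-v)/2}.$$

If v < v_A + v_B, this is less than 1 for large ω, and Theorem 3 applies.

If the power limit must hold in every execution, run the construction with P/2 and stop if the total energy would exceed nP. This changes the execution with exponentially small probability.

### Converses

We use the emulation argument of [DKS99]. Suppose the stated inequality fails. Replace each channel use by the following: Alice adds noise of level γ_B (or v_B), sends the result in the clear, and Bob adds noise of level γ_A (or v_A).

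The total noise is a permitted honest setting. A party who remembers its own added noise has a view that a cheater can obtain on the real channel. So a secure protocol for the channel would give a correct and private OT protocol with noiseless communication only.

No such protocol exists, even with real-valued messages. Take independent uniform inputs. Given the transcript, the two views are independent. Correctness then implies that S_c is predictable from the transcript and c. By Bob's privacy, c is nearly independent of the transcript and Alice's inputs. So both S₀ and S₁ are predictable from the transcript, contradicting Alice's privacy. ∎

## 4. Producing shared products

The first part of the protocol uses no inputs. It produces m instances of bits (a,α) for Alice and (b,β) for Bob. In most instances a⊕b = αβ, Alice does not know β, and Bob does not know α.

### Balancing the source

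Suppose σ_A < σ_B. Alice multiplies each x_i by an independent private sign of mean σ_A/σ_B. This gives a (ρσ_A/σ_B, σ_A, σ_A)-source, and ρσ_A/σ_B > σ_A². The case σ_B < σ_A is symmetric.

We may therefore assume a (ρ,σ,σ)-source with σ² < ρ.

### Parameters

Fix

$$h=50,\qquad \varepsilon=2^{-4h},\qquad \eta=1/15360.$$

These satisfy

$$\max\Big\{2\varepsilon,\ 5\sqrt\varepsilon,\ 2\big(2^{-h}+5(3/4)^{h-1}\big)\Big\}\le\eta. \tag{1}$$

Choose ρ₀ with σ² < ρ₀ < ρ. For an integer k, put s = σ^k and J = ⌈1/(ερ₀^k)⌉. Then Js² ≤ (2/ε)(σ²/ρ₀)^k, which tends to 0 as k grows. So we can fix k such that

$$J\rho_0^k\ge 1/\varepsilon,\qquad (1+s^2)^J\le 1+\varepsilon. \tag{2}$$

Let M = 4^J. All of these are constants, and the constants in Ω(·) may depend on them.

The growing parameter is d, a power of 256. Put m = 7680d, so that ηm = d/2. We use n = 2mMJk source pairs.

Define two polynomials on ℝ^J:

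$$F(z)=\prod_{i}(1+z_i)+\prod_{i}(1-z_i),$$

$$G(z)=\prod_{i}(1+s^2+2z_i)+\prod_{i}(1+s^2-2z_i)+2.$$

### Protocol, first part

**Step 1 (products).** Alice announces a uniformly random ordering of the n positions. Each party multiplies its signs in consecutive groups of k, which gives new pairs (X,Y). These pairs are arranged in *blocks* of J pairs. The blocks are arranged in *tables* of M blocks, and the tables in m *couples* of two tables.

**Step 2 (repetition).** For each block, Alice picks a fresh uniform sign r and sends rX_1,…,rX_J. Bob multiplies the i-th sign by Y_i and obtains Z ∈ {±1}^J. The block is *unanimous* if all entries of Z are equal.

**Step 3 (test).** Bob privately picks a uniformly random *test table* in each couple. Let $\hat F$ and $\hat G$ be the averages of F(Z) and G(Z) over all blocks of the test tables. He aborts unless

$$\hat F\ge1\quad\text{and}\quad \hat G\le(1+3\varepsilon)\hat F^2. \tag{3}$$

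If he does not abort, he announces the test tables, which are discarded. The other m tables are *kept*.

**Step 4 (selection).** The following is done in all kept tables in parallel.

Bob privately picks a uniformly random unanimous block I. If there is none, he picks a uniformly random block.

Start with the set of all M blocks and repeat 2J−1 times: Alice splits the current set uniformly at random into two equal halves, and Bob names the half containing I, which becomes the current set. Two blocks i₀ < i₁ remain.

Identify the signs +1, −1 with the bits 0, 1. Alice sets

$$a=r_{i_0},\qquad \alpha=r_{i_0}\oplus r_{i_1}.$$

Bob defines β by I = i_β, and lets b be the first entry of Z in block I.

### What the first part achieves

An *extended view* is a cheater's view together with extra information generated from Steps 1–4 and fresh coins. It is used only in the analysis.

A bit string is *d-hidden* given an extended view if, conditioned on that view, some set of at most d of its bits is fixed and the other bits are independent and uniform.

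**Proposition 4.** Each of the following holds except with probability 2^(−Ω(d)), uniformly over cheating strategies.

- **(a)** If both parties are honest, Bob does not abort, and a⊕b = αβ in all but at most d kept tables.
- **(b)** If Alice cheats, then Bob aborts or (β_1,…,β_m) is d-hidden given a suitable extension of her view.
- **(c)** If Bob cheats, then he aborts or (α_1,…,α_m) is d-hidden given a suitable extension of his view.

## 5. Proof of Proposition 4

### 5.1 Four lemmas

The first lemma is the non-manipulability property.

**Lemma 5.** Let Z_1,…,Z_J be independent signs with mean vector t.

1. The block is unanimous with probability 2^(−J)F(t). Also E F(Z) = F(t) and E G(Z) = G(t).
2. If |t_i| ≤ s for all i, then F(t)² ≤ G(t).
3. If t = (τ,…,τ) with ρ₀^k ≤ τ ≤ 1, then F(t) ≥ 1/ε and G(t) ≤ (1+2ε)F(t)².

*Proof.* Part 1 follows from independence, since F and G are multilinear.

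For part 2, expand

$$F(t)^2=\prod(1+t_i)^2+\prod(1-t_i)^2+2\prod(1-t_i^2).$$

Now use 0 ≤ (1±t_i)² ≤ 1+s²±2t_i and 0 ≤ 1−t_i² ≤ 1.

For part 3, (2) gives F(t) ≥ (1+τ)^J ≥ Jτ ≥ 1/ε. It also gives

$$\begin{aligned}
G(t)-2&=2\sum_{i\text{ even}}\binom Ji(2\tau)^i(1+s^2)^{J-i}\\
&\le(1+\varepsilon)\cdot2\sum_{i\text{ even}}\binom Ji(2\tau)^i(1+\tau^2)^{J-i}\\
&=(1+\varepsilon)\big((1+\tau)^{2J}+(1-\tau)^{2J}\big)\le(1+\varepsilon)F(t)^2.
\end{aligned}$$

Finally, 2 ≤ εF(t)². ∎

**Lemma 6 (selection).** Suppose the M blocks of a table are unanimous independently, with probabilities p_1,…,p_M. Let π be the law of I. For every p ∈ (0,1],

$$\sum_i\Big|\pi(i)-\frac1M\Big|\le\frac2M\sum_i\frac{|p_i-p|}{p}.$$

*Proof.* Take independent uniform ξ_i ∈ [0,1] and a uniformly random order of the blocks. Let I be the first block with ξ_i < p_i, and let I′ be the first with ξ_i < p. In either case, use the first block in the order if none qualifies. Then I has law π and I′ is uniform.

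If I ≠ I′, then there is a first block i with ξ_i < max(p_i,p), and it satisfies ξ_i ≥ min(p_i,p). For a given i, summing over its position in the order bounds this probability by

$$|p_i-p|\cdot\frac1M\sum_{j\ge0}(1-p)^j=\frac{|p_i-p|}{Mp}.$$

Sum over i. The ℓ₁ distance between the two laws is at most 2Pr[I ≠ I′]. ∎

**Lemma 7 (halving).** Suppose that, before Step 4, a random set of blocks in a table is marked, with expected size at most 2^(−h)M. Suppose Alice splits honestly. However Bob chooses the halves, both final blocks are marked with probability at most 5(3/4)^(h−1).

*Proof.* Let N_j be the number of marked blocks left after j rounds, and put ν_j = E(N_j−1)₊.

Given N_j = N ≥ 1, the halves contain N/2 ± D marked blocks. The hypergeometric variance formula gives E D² ≤ N/4. So the larger count, which is at least 1, has mean at most (N+√N)/2. With w = (N−1)₊, we get

$$\mathbb E[(N_{j+1}-1)_+\mid N_j=N]\le\frac w2+\frac{\sqrt{1+w}-1}{2}.$$

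This also holds for N = 0. Since √(1+w) − 1 ≤ min(√w, w/2), Jensen's inequality gives

$$\nu_{j+1}\le\tfrac12(\nu_j+\sqrt{\nu_j})\qquad\text{and}\qquad \nu_{j+1}\le\tfrac34\nu_j.$$

The first bound implies $\sqrt{\nu_{j+1}}\le(\sqrt{\nu_j}+\tfrac12)/\sqrt2$. Iterating,

$$\sqrt{\nu_j}\le2^{-j/2}\sqrt{\nu_0}+1.21.$$

Since ν₀ ≤ 2^(2J−h), we obtain ν_{2J−h} ≤ 2.21² < 5. Apply the second bound to the remaining h−1 rounds. At the end, ν_{2J−1} is exactly the probability that both remaining blocks are marked. ∎

The last lemma handles attacks that coordinate different tables. The *bias* of a bit is |Pr[0] − Pr[1]|.

**Lemma 8 (parallel play).** An adversary plays m finite games in parallel, and its moves may depend on the whole history. Assume the following.

- At each random step, the games move independently given the history. The law of each game's move depends only on that game's own history.
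- At the end, each game has a hidden bit. These bits are independent given the history, and the bias u_j of bit j depends only on the history of game j.

Let V_j be the maximum of E u_j when game j is played alone. If ΣV_j ≤ d/2, then the history can be extended so that the bits are d-hidden except with probability (√e/2)^d.

*Proof.* Let V_j(H) be the optimal expected final bias in game j from history H. An adversary's move cannot increase V_j(H), and a random move preserves its expectation. By independence, ∏_j(1+V_j(H)) is a supermartingale. Hence

$$\mathbb E\prod_j(1+u_j)\le\prod_j(1+V_j)\le e^{d/2}.$$

A bit of bias u can be generated as follows: with probability u it is set to its likelier value, and otherwise it is uniform. Couple the hidden bits to such choices, independently given the history. Extend the history by the set R of bits for which the first case occurs.

The bits in R are then fixed, and the others are independent and uniform. Also $\mathbb E\,2^{|R|}=\mathbb E\prod(1+u_j)$. Markov's inequality gives Pr[|R| > d] ≤ (√e/2)^d. ∎

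### 5.2 Both parties honest

By (S1) and Azuma's inequality, the average θ of e_1,…,e_n is at least ρ₀ except with probability 2^(−Ω(d)). Condition on such a value θ.

After Step 1, the reordered sequence of the e_i is uniform among sequences with average θ. This is the law of i.i.d. signs of mean θ, conditioned on having average θ. That event has probability at least 1/(n+1), because it is the mode of a binomial distribution.

F, G and unanimity are unchanged under Z → −Z. A table satisfies a⊕b = αβ exactly when X_1Y_1 = +1 in block I. So the events in (a) depend only on the reordered e_i and Bob's coins. At the cost of a factor n+1 in the failure probability, we may therefore assume that the e_i are i.i.d. with mean θ.

The products XY are then i.i.d. with mean τ = θ^k ≥ ρ₀^k. Let f and g be the values of F and G at (τ,…,τ). By Hoeffding's inequality, $|\hat F-f|\le\varepsilon$ and $|\hat G-g|\le\varepsilon$ except with probability 2^(−Ω(d)), uniformly in τ. In that case Lemma 5(3) gives $\hat F\ge(1-\varepsilon^2)f\ge1$ and

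$$\hat G\le(1+2\varepsilon+\varepsilon^3)f^2\le(1+3\varepsilon)(1-\varepsilon^2)^2f^2\le(1+3\varepsilon)\hat F^2.$$

So the test passes.

A kept table has no unanimous block with probability at most (1−2^(−J))^M ≤ exp(−2^J) ≤ ε. A unanimous block has the wrong sign with conditional probability (1−τ)^J/f ≤ ε. So the kept tables fail independently, each with probability at most 2ε ≤ η. Since ηm = d/2, a Chernoff bound proves (a).

### 5.3 Cheating Alice

Condition on Alice's view at the end of Step 2. Her ordering and her messages are then fixed. By (S2), all entries of all vectors Z are independent, with means of absolute value at most σ^k = s. Each block thus has a fixed mean vector t to which Lemma 5(2) applies.

Let $\bar F$ and $\bar G$ be the averages of F(t) and G(t) over the blocks of the kept tables.

For one couple, take the average of F(Z) over its test table and subtract the average of F(t) over its kept table. This difference has mean zero, by Lemma 5(1) and Bob's uniform choice. The differences are independent across couples and bounded by a constant. The same is true for G. By Hoeffding's inequality, except with probability 2^(−Ω(d)),

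$$|\hat F-\bar F|\le\varepsilon,\qquad|\hat G-\bar G|\le\varepsilon. \tag{4}$$

Extend Alice's view by the choice of test tables and all vectors Z in them. This determines whether (3) and (4) hold. It does not change the law of the vectors Z in the kept tables.

Suppose (3) and (4) hold. Averaging over the kept blocks and using Lemma 5(2),

$$\begin{aligned}
\operatorname{avg}\,(F(t)-\hat F)^2
&\le\bar G-2\hat F\bar F+\hat F^2\\
&\le(1+3\varepsilon)\hat F^2+\varepsilon-2\hat F(\hat F-\varepsilon)+\hat F^2\\
&\le6\varepsilon\hat F^2.
\end{aligned}\tag{5}$$

Bob's indices I_1,…,I_m are independent given the extended view. Let π_j be their laws. Apply Lemma 6 with $p=2^{-J}\hat F$. This lies in (0,1], because $\hat F\ge1$ and F(Z) ∈ {0, 2^J}. By Cauchy–Schwarz, (5) and (1),

$$\sum_j\sum_i\Big|\pi_j(i)-\frac1M\Big|\le2m\sqrt{6\varepsilon}\le\eta m=d/2. \tag{6}$$

Step 4 now consists of m games as in Lemma 8, with hidden bits β_j. Indeed, each answer of Bob only restricts one I_j to a subset, so the I_j remain conditionally independent.

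In a single game, a deterministic strategy is optimal for Alice. Such a strategy partitions the M blocks into the possible final pairs. The expected bias of β_j is

$$\sum_{\text{pairs }\{i_0,i_1\}}|\pi_j(i_0)-\pi_j(i_1)|\le\sum_i\Big|\pi_j(i)-\frac1M\Big|.$$

So ΣV_j ≤ d/2 by (6), and Lemma 8 proves (b).

### 5.4 Cheating Bob

Condition on Bob's view at the end of Step 1. By (S3), Alice's signs X are independent, with means of absolute value at most s.

Consider one block, with means t_1,…,t_J. Given r, the message w = rX has probability 2^(−J)L_r(w), where L_r(w) = ∏(1 + r w_i t_i). The posterior mean of r is μ = (L₊−L₋)/(L₊+L₋).

Write E_U for expectation over uniform w. The triangle inequality, the symmetry w → −w, Cauchy–Schwarz and (2) give

$$\mathbb E|\mu|=\tfrac12\mathbb E_U|L_+-L_-|\le\mathbb E_U|L_+-1|\le\Big(\prod(1+t_i^2)-1\Big)^{1/2}\le\sqrt\varepsilon=2^{-2h}.$$

Mark a block if |μ| > 2^(−h). By Markov's inequality, the expected number of marked blocks in a table is at most 2^(−h)M.

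Given the messages of Step 2, the signs r of different blocks are independent. Steps 3 and 4 tell Bob nothing further about them. So the bits α are conditionally independent, and each has bias $|\mu_{i_0}\mu_{i_1}|$. This is at most 2^(−h) unless both final blocks are marked. By Lemma 7, the optimal expected bias for a fixed table is at most 2^(−h) + 5(3/4)^(h−1).

Regard each couple as one game. It consists of Alice's messages in Step 2, Bob's choice of a table, and Step 4. Its value is at most the sum of the values of its two tables, which is at most η by (1). Lemma 8 proves (c). ∎

## 6. From shared products to string OT

### 6.1 Two published tools

**Function fields.** Let 𝔽 be the field with 2¹⁶ elements. The Garcia–Stichtenoth tower [GS96] provides, for every d = 256^i with i ≥ 1, a function field over 𝔽 of genus at most d with at least 255d rational places.

Fix one rational place P_∞. Fix disjoint sets U and T of other rational places, with |U| = 10d and |T| = 30d. Let L(j) be the space of functions with no poles outside P_∞ and pole order at most j at P_∞.

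Products of functions in L(13d) lie in L(26d), and a nonzero function in L(j) has at most j zeros. Together with Riemann–Roch, this gives:

- **(R1)** Evaluation of L(13d) at any set of at most 11d places of U ∪ T is surjective.
- **(R2)** Evaluation of L(26d) on T is injective. Its image C ⊂ 𝔽^T has minimum distance at least 4d and dimension more than 25d.

Fix a linear complement W of C in 𝔽^T. Then |W| ≤ 2^(80d).

**Leftover hash lemma** [DORS08]. Suppose a bit string K can be guessed from side information Q with probability at most 2^(−j). Let H be an independent, uniformly random 𝔽₂-linear map with ℓ output bits. Then (Q,H,H(K)) is within statistical distance ½·2^((ℓ−j)/2) of (Q,H,uniform).

### 6.2 Protocol, second part

Alice's inputs S₀, S₁ have 16d bits each. Assign 256 of the m = 256·30d instances from the first part to each place of T. Fix a basis ω_1,…,ω_16 of 𝔽 over 𝔽₂.

**Step 5 (multiplication).** Alice picks Δ ∈ L(13d) uniformly. Bob picks χ ∈ L(13d) uniformly subject to χ = c at every place of U. This is possible by (R1).

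For each place P ∈ T, write Δ(P) = Σ Δ_i ω_i and χ(P) = Σ χ_j ω_j with binary coefficients. For each pair (i,j), use one instance (a,α;b,β). Alice sends x′ = Δ_i⊕α, and Bob sends y′ = χ_j⊕β. They compute

$$A_P=\sum_{i,j}(a\oplus\Delta_iy')\,\omega_i\omega_j,\qquad B_P=\sum_{i,j}(b\oplus x'\beta)\,\omega_i\omega_j,$$

where each summand uses its own instance.

**Step 6 (transfer).** Alice writes A = φ|_T + w with φ ∈ L(26d) and w ∈ W. She sets

$$K_0=\varphi|_U,\qquad K_1=(\varphi+\Delta)|_U.$$

She picks independent uniform 𝔽₂-linear maps H₀, H₁ from 𝔽^U to {0,1}^(16d). She sends

$$w,\quad H_0,\quad H_1,\quad S_0\oplus H_0(K_0),\quad S_1\oplus H_1(K_1).$$

**Step 7 (decoding).** Bob finds ψ ∈ L(26d) such that ψ|_T is within Hamming distance d of B + w. If there is none, he takes ψ = 0 and does not report this. He outputs the c-th masked string XORed with H_c(ψ|_U).

### 6.3 Correctness

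If a⊕b = αβ, then

$$(a\oplus\Delta_iy')\oplus(b\oplus x'\beta)=\Delta_i\chi_j.$$

So, outside the failure event of Proposition 4(a), A_P + B_P = Δ(P)χ(P) at all but at most d places. Since the characteristic is 2, B + w is within distance d of the codeword (φ+Δχ)|_T.

By (R2), ψ = φ + Δχ. Hence ψ|_U = (φ + cΔ)|_U = K_c, and Bob outputs S_c.

### 6.4 Security against Alice

Steps 1–4, including the decision to abort, do not depend on c. Afterwards Bob sends only the bits y′.

Condition on an extended view for which the bits β are d-hidden. The messages masked by the uniform bits β are uniform and independent of χ. The other messages depend only on the values of χ at a fixed set of at most d places of T. By (R1), those values are uniform for either value of c.

So, by Proposition 4(b), Alice's views for c = 0 and c = 1 are within statistical distance 2^(−Ω(d)).

The simulator samples a view of Alice from the execution with c = 0. If Bob aborts in that view, the simulator aborts. Otherwise, for each j ∈ {0,1}, it samples S_j from the law of Bob's output in the execution with c = j, conditioned on that view. It uses a default where this law is undefined. It submits (S₀,S₁) and outputs the view.

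For either c, the real and ideal executions apply the same conditional law to views that are 2^(−Ω(d))-close. So the executions are 2^(−Ω(d))-close.

### 6.5 Security against Bob

Condition on an extended view for which the bits α are d-hidden. By the same masking argument, Alice's messages in Step 5 reveal only information about the values of Δ at a fixed set of at most d places of T. By (R1), these values are independent of Δ|_U.

So, given Bob's extended view 𝒱 after Step 5, the vector K₀ + K₁ = Δ|_U is uniform on 2^(160d) values. This holds whatever bits y′ he sends.

The message w has at most 2^(80d) possible values. Except with probability 2^(−8d), its actual value has conditional probability at least 2^(−88d) given 𝒱. Fix such a pair (𝒱,w). Every value of (K₀,K₁) then has conditional probability at most 2^(−72d).

Define c\* = 1 if the actual value of K₀ has conditional probability at most 2^(−36d), and c\* = 0 otherwise. At most 2^(36d) values of K₀ lead to c\* = 0. Hence, for every z,

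$$\Pr[c^*=1,\ K_0=z]\le2^{-36d},\qquad \Pr[c^*=0,\ K_1=z]\le2^{36d}\cdot2^{-72d}=2^{-36d}.$$

The maps H₀, H₁ are independent of (K₀,K₁,c\*). So $H_{c^*}$ and $H_{1-c^*}$ are also independent uniform maps, independent of that triple. Consider the side information

$$Q=\big(c^*,\,H_{c^*},\,H_{c^*}(K_{c^*})\big).$$

For each value of the map $H_{c^*}$, the other two components take at most 2^(16d+1) values. So $K_{1-c^*}$ can be guessed from Q with probability at most 2^(16d+1−36d).

By the leftover hash lemma, $H_{1-c^*}(K_{1-c^*})$ is within distance 2^(−2d) of uniform, jointly with Q and $H_{1-c^*}$.

The simulator plays Alice's part, which needs no inputs until the two masked strings are sent. It samples the extension of the view, computes c\*, and obtains $S_{c^*}$ from the ideal OT. It sends that string correctly masked, and a uniform string in place of the other. By the bounds above and Proposition 4(c), the simulation error is 2^(−Ω(d)).

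### 6.6 Rate and rounds

The protocol transfers strings of 16d bits using 15360·MJk·d source pairs, with error 2^(−Ω(d)). It has O(J) noiseless rounds, independently of d.

For an arbitrary number of source pairs, take the largest admissible d. This loses at most a factor of 256 in the rate. Theorem 3 follows, and with it Theorems 1 and 2. ∎

## 7. Concluding remarks

These theorems determine exactly when binary and Gaussian unfair channels give OT. They also show that feasibility and positive malicious OT capacity have the same threshold. By [Kil88], each such channel is either trivial or complete for secure two-party computation.

The rate proved here is extremely small, and we have not optimised it. The value of the OT capacity of a non-trivial unfair channel remains open.

## References

- [BJMY22] A. Budkuley, P. Joshi, M. Mamindlapally, A. Yadav. On reverse elastic channels and the asymmetry of commitment capacity under channel elasticity. IEEE JSAC, 2022. arXiv:2111.08477.
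- [BJMY23] A. Budkuley, P. Joshi, M. Mamindlapally, A. Yadav. On the (im)possibility of commitment over Gaussian unfair noisy channels. ISIT 2023.
- [CC06] H. Chen, R. Cramer. Algebraic geometric secret sharing schemes and secure multi-party computations over small fields. CRYPTO 2006.
- [CCM98] C. Cachin, C. Crépeau, J. Marcil. Oblivious transfer with a memory-bounded receiver. FOCS 1998.
- [CDLR16] I. Cascudo, I. Damgård, F. Lacerda, S. Ranellucci. Oblivious transfer from any non-trivial elastic noisy channel via secret key agreement. TCC 2016-B.
- [CDN20] C. Crépeau, R. Dowsley, A. Nascimento. On the commitment capacity of unfair noisy channels. IEEE Trans. Inf. Theory, 2020. arXiv:1905.10921.
- [CK88] C. Crépeau, J. Kilian. Achieving oblivious transfer using weakened security assumptions. FOCS 1988.
- [Cré97] C. Crépeau. Efficient cryptographic protocols based on noisy channels. EUROCRYPT 1997.
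- [DFMS04] I. Damgård, S. Fehr, K. Morozov, L. Salvail. Unfair noisy channels and oblivious transfer. TCC 2004.
- [DFRSS07] I. Damgård, S. Fehr, R. Renner, L. Salvail, C. Schaffner. A tight high-order entropic quantum uncertainty relation with applications. CRYPTO 2007.
- [DKS99] I. Damgård, J. Kilian, L. Salvail. On the (im)possibility of basing oblivious transfer and bit commitment on weakened security assumptions. EUROCRYPT 1999.
- [DORS08] Y. Dodis, R. Ostrovsky, L. Reyzin, A. Smith. Fuzzy extractors: how to generate strong keys from biometrics and other noisy data. SIAM J. Comput., 2008.
- [GS96] A. Garcia, H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. J. Number Theory 61, 1996.
- [GW13] E. Graves, T. F. Wong. A coding approach to guarantee information integrity against a Byzantine relay. arXiv:1302.0059, 2013.
- [HIKN08] D. Harnik, Y. Ishai, E. Kushilevitz, J. B. Nielsen. OT-combiners via secure computation. TCC 2008.
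- [HMSS19] I. Haitner, N. Mazor, R. Shaltiel, J. Silbak. Channels of small log-ratio leakage and characterization of two-party differentially private computation. TCC 2019. arXiv:2105.00770.
- [IKOPSW11] Y. Ishai, E. Kushilevitz, R. Ostrovsky, M. Prabhakaran, A. Sahai, J. Wullschleger. Constant-rate oblivious transfer from noisy channels. CRYPTO 2011.
- [Kil88] J. Kilian. Founding cryptography on oblivious transfer. STOC 1988.
- [KMS16] D. Khurana, H. K. Maji, A. Sahai. Secure computation from elastic noisy channels. EUROCRYPT 2016.
- [Mau93] U. Maurer. Secret key agreement by public discussion from common information. IEEE Trans. Inf. Theory, 1993.
- [NOVY98] M. Naor, R. Ostrovsky, R. Venkatesan, M. Yung. Perfect zero-knowledge arguments for NP using any one-way permutation. J. Cryptology, 1998.
- [OZ20] F. Oggier, G. Zémor. Coding constructions for efficient oblivious transfer from noisy channels. arXiv:2008.13551, 2020.
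- [Wul07] J. Wullschleger. Oblivious-transfer amplification. EUROCRYPT 2007.
- [Wul09] J. Wullschleger. Oblivious transfer from weak noisy channels. TCC 2009.
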